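\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\E{\mathbb E}
\newcommand\Gm{\mathbb G_m}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}
\newcommand\uno{\mathbf 1}
\newcommand\ta{{}^{\tau}\!}
\newcommand\DM{{\sf DM}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\FT{\mathrm{FT}}
\newcommand\dv{\mathrm{div}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\em Proof}.}{\hfill$\square$\par\medskip}
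\begin{document}

\title{\bf Finite dimensional motives of elliptic and K3 surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}

An object of a $\Q$-linear pseudoabelian symmetric monoidal category has wedge powers and symmetric powers, cut out of its tensor powers by the two characters of the symmetric group. It is evenly finite dimensional if some wedge power vanishes, and oddly finite dimensional if some symmetric power vanishes. A direct sum of objects of these two kinds is called finite dimensional. Kimura and O'Sullivan conjectured that every Chow motive with rational coefficients is finite dimensional, see \cite{Ki}, \cite{AK}.

Kimura proved this for curves, and hence for motives of abelian type. Guletski\v\i\ \cite{Gu} extended it to open and singular curves in characteristic zero, by studying wedge powers in distinguished triangles. The problem behind that work is the case of surfaces. For complex surfaces with $p_g=0$ it is equivalent to Bloch's conjecture \cite{GP}, for which see the recent preprint \cite{OA1}. For $p_g>0$ the examples in the literature are of abelian type. They include K3 surfaces of Picard rank at least $19$ \cite{Pe} and some families of rank $16$ \cite{FF}. An argument of Voisin \cite{Vo} reduces K3 surfaces of low degree to the algebraicity of the Kuga--Satake correspondence, which is announced in \cite{OA2}. That argument needs a rationally connected family. It does not reach K3 surfaces of arbitrary degree, or general surfaces of Kodaira dimension one.

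We settle both of these cases over finite fields of odd characteristic, without using the Kuga--Satake construction or the Tate conjecture.

\begin{theorem}\label{main1}
Let $S$ be a smooth projective surface over a finite field of odd characteristic, or over the algebraic closure of such a field. If $S$ is not of general type, then its Chow motive is finite dimensional. In particular this holds for all elliptic surfaces and all K3 surfaces.
\end{theorem}

Over a finite field, finite dimensionality controls higher $K$-theory by an argument of Soul\'e and Kahn \cite{So}, \cite{Ka}. We obtain Parshin's conjecture for these surfaces.

\begin{theorem}\label{main2}
Let $S$ be a smooth projective surface, not of general type, over a finite field of odd characteristic. Then $K_n(S)\otimes\Q=0$ for all $n>0$. If $E$ is an elliptic curve over a global function field of odd characteristic, then $\dim K_2(E)\otimes\Q$ is the number of places of split multiplicative reduction.
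\end{theorem}

Some special K3 surfaces were treated by Gregory \cite{Gr}. The lower bound for the rank of $K_2(E)$ is due to Kondo and Yasuda \cite{KY}.

The proof of Theorem \ref{main1} has two ideas. The first is a construction of algebraic cycles. By Drinfeld's theorem an elliptic curve $E$ with a split multiplicative place is dominated by a moduli curve of shtukas with one leg. Logan and Weinstein \cite{LW} conjectured that products of $k$ fibres of $E$ are related by algebraic correspondences to shtukas with $k$ legs. They proved this for $k=2$ and curves with tame conductor of degree four over the projective line, and for $k=3$ and the Legendre curve. We prove a birational form of their conjecture for infinitely many $k$.

\begin{theorem}\label{main3}
Let $E$ satisfy the conditions of Section \ref{ell}; in odd characteristic every non-isotrivial $E$ does so after a finite extension. Let $k$ be a power of $2$, and let $Y$ be the stack of rank two shtukas of Section \ref{sht}, with fixed determinant and generic legs $x_1,\dots,x_k$. Then, for some quasi-compact open $Y^0\subset Y$, an algebraic correspondence induces a non-zero map
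$$H^1(E_{x_1})\otimes\dots\otimes H^1(E_{x_k})\longrightarrow H^k(Y^0).$$
\end{theorem}

Unlike \cite{LW}, we do not ask the correspondence to have proper support. To construct it we observe that the tensor product of three rank two shtukas is symplectic, and we attach to a symplectic shtuka a cycle class of half dimension. The resulting correspondence doubles the number of legs. It is modelled on the theta kernel for $SL_2^3\subset Sp_8$ (Shimizu \cite{Sh}; see \cite{Ly} for theta sheaves) and on the higher theta series of Feng, Yun and Zhang \cite{FYZ}, \cite{FK}. The linear algebra is Thomas's description of the Maslov index \cite{Th}.

The second idea is to transport Poisson summation from shtukas to $E$ along these correspondences. This gives a motivic substitute for the descent of the Fourier transform in Drinfeld's construction of automorphic sheaves \cite{Dr3}. There descent is deduced from a vanishing theorem of Deligne. We argue in the opposite direction, and find that a wedge power of the motive of a quadratic twist of $E$ vanishes. Removing the twist introduces motives of fibres. These have the parity that the theorem of \cite{Gu} does not cover, and we eliminate them with the Frobenius endomorphism.

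Section 2 collects the results on motives and shtukas that we quote. Theorem \ref{main3} is proved in Section 3, and Theorems \ref{main1} and \ref{main2} in Section 4.

\section{Preliminary results}

\subsection{\it Basics on motives and weights}

Throughout, $q$ is a power of an odd prime $p$, and $\F$ is an algebraic closure of $\F_q$. We fix a non-trivial additive character $\psi$ of $\F_q$, and write $L_\psi(f)$ for the Artin--Schreier sheaf, or motive, of a function $f$. Cohomology has coefficients in $\overline\Q_\ell$, and we omit Tate twists in it. We give cycles and motives the same coefficients, which does not affect the vanishing of a wedge power. Motives are cohomological.

We use the following results of \cite{Ki}. Motives of curves are finite dimensional. Finite dimensionality passes to sums, tensor products and direct summands. A homologically trivial endomorphism of a finite dimensional motive is nilpotent. In particular, a surface dominated by a surface with finite dimensional motive has finite dimensional motive.

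Let $\DM(B)$ be the category of constructible Beilinson motives over $B$. It has six operations and an $\ell$-adic realization commuting with them, and geometric stalks detect isomorphisms \cite{CD1}, \cite{CD2}. We write $h$ and $h_c$ for the two direct images to a point.

The category has a weight structure \cite{He}, \cite{Bo}. ``Pure'' will mean pure of weight $0$. The unit on a regular scheme is pure. The functors $f_!$ and $f^*$ preserve weights $\le0$, while $f_*$ and $f^!$ preserve weights $\ge0$. Smooth pullback and $(n)[2n]$ preserve both. If $\cA$ has weights $\le0$ and $\cA'$ has weights $\ge0$, then $\Hom(\cA,\cA'[1])=0$.

Call a morphism $\cA\to\cA^\natural$ a {\em hull} if $\cA^\natural$ is pure and the cone has weights $\le0$.

\begin{lemma}\label{weights}
{\rm(a)} A motive of weights $\le0$ has a hull. Every morphism from it to a pure motive factors through any of its hulls.

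{\rm(b)} Let $B'$ be an open subset of a vector bundle over an open subset of $B$. Every morphism between the pullbacks to $B'$ of two pure motives on $B$ comes from $B$.
\end{lemma}

\begin{pf}
A weight truncation is a hull, and the factorization follows from the vanishing of $\Hom$ above. Pullback to a vector bundle is fully faithful. The obstruction to extending a morphism across a closed subset $i$ lies in $\Hom(i^*\cA,i^!\cA'[1])=0$.
\end{pf}

\subsection{\it Elliptic surfaces}\label{ell}

Until Section \ref{end} we fix a relatively minimal elliptic surface $\pi:S\to C$ over $\F_q$, with a section and with generic fibre $E$. We assume that:
\begin{itemize}
\item $C$ has genus $g\ge2$;
\item the singular fibres are split multiplicative, and lie over a non-empty set $N\subset C(\F_q)$;
\item $C^\circ=C-N$ has rational points $v$ and $v'$ with $E_v$ supersingular and $E_{v'}$ ordinary.
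\end{itemize}
For a non-isotrivial curve all this holds after a finite extension, by semistable reduction and surjectivity of the $j$-map. Fix a point $\infty\in N$.

Let $\alpha_u,\beta_u$ be the Frobenius eigenvalues of the fibre at a closed point $u\in C^\circ$. For an effective divisor $D=\sum n_uu$ on $C^\circ$ put
$$a_D=\prod_u\ \sum_{i=0}^{n_u}\alpha_u^i\beta_u^{n_u-i}.$$

The section and the components of the fibres give the usual decomposition
\begin{equation}\label{dec}
\pi_*\uno=\uno\oplus\cE\oplus\uno(-1)[-2]\oplus(\hbox{Lefschetz motives supported on }N).
\end{equation}
Here $\cE$ is the anti-invariant part, under inversion, of the relative motive of the Weierstrass model. It is pure. Its stalks are $h^1(E_x)$ on $C^\circ$ and $\uno[-1]$ on $N$. Up to shift, its realization is the intermediate extension of the local system $\rho$ with stalks $H^1(E_x)$.

Let $K$ be a finitely generated extension of $\F(C^k)$, and let $x_1,\dots,x_k\in C^\circ(K)$ be the tautological points. Put
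$$\E_k=H^1(E_{x_1})\otimes\dots\otimes H^1(E_{x_k}).$$
The geometric monodromy of $\rho$ is Zariski dense in $SL_2$. So $\E_k$ is self-dual, and irreducible under every open subgroup of $\Gal(\overline K/K)$. The {\em multiplicity} of $\E_k$ in a Galois module means its Jordan--H\"older multiplicity for a sufficiently small open subgroup. It does not change when $K$ is enlarged.

\begin{lemma}\label{ess}
$\E_k$ does not occur in the cohomology, with or without supports, of a variety of dimension $<k$ over $\overline K$. Hence, for smooth $X$ of dimension $k$, it does not occur in the kernel or cokernel of $H^k_c(X)\to H^k(X)$, or of restriction to a dense open subset.
\end{lemma}

\begin{pf}
By alterations \cite{dJ} it suffices to treat smooth projective varieties of dimension $d<k$. Take a discrete valuation of $K$ centred at $(\infty,\dots,\infty)$. All the $E_{x_i}$ have multiplicative reduction there, so the $k$-th power of the monodromy logarithm is non-zero on $\E_k$. On a smooth projective variety of dimension $d$ its $(d+1)$-st power vanishes, by \cite{dJ} and \cite{RZ}.
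\end{pf}

\subsection{\it Shtukas and their cohomology}\label{sht}

Let $\cC$ be the orbifold obtained from $C$ by taking a square root at each point of $N$, and let $\omega$ be its canonical bundle. Call a line bundle {\em odd} if $\mu_2$ acts non-trivially on it at every orbifold point. Thus $\omega$ is odd, and a rank two bundle with odd determinant is a rank two bundle on $C$ with a line in each fibre over $N$. For a bundle $V$ on $\cC\times B$ put $\ta V=(1\times\Fr)^*V$, where $\Fr$ is the absolute $q$-Frobenius of $B$.

Take points $x_1,\dots,x_k\in C^\circ(B)$, called legs, and signs $\epsilon_i=\pm1$ with sum $d$. A {\em determinant datum} is an odd line bundle $\cN$ on $\cC\times B$ with an isomorphism
$$\nu:\cN\bigl(\textstyle\sum\epsilon_ix_i\bigr)\cong\ta\cN(d\infty).$$
Let $Y(\cN,\nu)\to B$ classify chains of rank two bundles $V_0,\dots,V_k$ with isomorphisms
$$V_k\cong\ta V_0(\tfrac d2\infty),\qquad \det V_0\cong\cN,$$
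compatible with $\nu$. Here $V_i$ is a modification of $V_{i-1}$ of length one at $x_i$, upwards or downwards according to $\epsilon_i$. This is a separated Deligne--Mumford stack, smooth of relative dimension $k$. Its quasi-compact open substacks are quotients of quasi-projective schemes by finite groups. See \cite{Va}, \cite{YZ}.

Now let the legs be the generic points of Section \ref{ell}, and work over $\overline K$. By Lang's theorem, twisting by a chain of line bundles makes all signs positive, and we assume this unless stated otherwise. The isomorphism classes of determinant data form a torsor under $\Pic(C)(\F_q)$. The Galois group of $\F(C^k)$ permutes those of a given degree transitively, because the Lang cover of $C$ is geometrically connected. Twisting $V$ by $\cO(\frac12\infty)$ raises the degree by one. So the stacks $Y=Y(\cN,\nu)$ are all conjugate, and the following statement does not depend on the datum.

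\medskip\noindent
$(\mathrm M_k)$\quad {\em For some quasi-compact open $Y^0\subset Y$, an algebraic correspondence induces a non-zero map $\E_k\to H^k(Y^0)$.}

\medskip
Let $M$ be a line bundle on $C$ and $P$ a non-zero section of $M^2$, both over $\F_q$, with $\dv P\subset C^\circ$. Let $Z_P$ classify pairs $V,V'\in Y$ with a morphism of shtukas $\varphi:V\to V'\otimes M$ such that $\det\varphi=P$. This is the Hecke correspondence of $\dv P$, twisted by $M$. It is finite \'etale over both factors, and $Z_1$ is the diagonal.

\begin{proposition}\label{mult}
Let $k$ be even, and let $(\cN,\nu)$ be defined over $K$. Then $\E_k$ has multiplicity one in $H^k_c(Y)$. The constituent is isomorphic to $\E_k$ as a module over the whole group $\Gal(\overline K/K)$, and $Z_P$ acts on it by $a_{\dv P}$.
\end{proposition}

\begin{pf}
Consider $GL_2$-shtukas with $k$ legs of standard type and one more leg $u$ of type $\det^{-k/2}$. Give them a $\Gamma_0(N)$-structure and a trivialization of the determinant at $\infty$, and divide by the twisting action of $\cO(\infty)$. Let $\mathrm{Sht}$ be the geometric generic fibre. We only consider Galois automorphisms that fix $\overline{\F(u)}$. Twisting by a line bundle over that field moves the last leg to $\infty$. The determinant then decomposes $\mathrm{Sht}$ into $2h$ stacks $Y(\cN,\nu)$, where $h=\#\Pic^0(C)(\F_q)$.

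We quote three results.
\begin{enumerate}
\item The cuspidal subspace of $H^k_c(\mathrm{Sht})$ is finite dimensional. It is the kernel of the constant term map to the cohomology of shtukas for the torus, which are zero dimensional \cite{Xu}.
\item The Galois group acts on it through one copy of the Galois group of $\F_q(C)$ for each leg. It is a direct sum of subspaces $H_\sigma$, indexed by semisimple two dimensional representations $\sigma$ of that group \cite[\S1]{LZ}. By the Eichler--Shimura relations \cite[Prop.~7.1]{La}, an element $\gamma$ of one of the first $k$ copies has on $H_\sigma$ only eigenvalues of $\sigma(\gamma)$.
\item For irreducible $\sigma$, the Galois and Hecke module $H_\sigma$ is the tensor product of $\sigma^{\boxtimes k}$ with the space of cusp forms of the given level belonging to $\sigma$ \cite[Cor.~2.1]{LZ}.
\end{enumerate}
By 1 and 2, $\E_k$ occurs only in the $H_\sigma$ with $\sigma$ irreducible. By 3, it occurs exactly when $\sigma$ is a twist of $\rho$ by a character. Let $\Pi$ be the cuspidal representation of $E$, which is Steinberg along $N$. We must count the vectors of the given level in its twists $\Pi\otimes\eta$.

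Such a vector forces $\eta$ to be unramified outside $\infty$ and tame at $\infty$. Since $\eta$ is trivial on $\F_q^\times$, it is then unramified. Also $\eta(\infty)^2=1$. There are $2h$ such characters, and each contributes one vector. The $2h$ pieces of $\mathrm{Sht}$ are conjugate, so each has multiplicity one.

The eigenvalue of $Z_P$ is $a_{\dv P}\,\eta(\dv P)\,\eta(M)^{-2}=a_{\dv P}$. Finally, all these vectors have level $\Gamma_0(N)$, so the constituent does not depend on the trivialization at $\infty$. The characters $\eta^{\boxtimes k}$ become trivial on the Lang cover, hence on $\Gal(\overline K/K)$.
\end{pf}

For $k=1$ the dual of a shtuka is an elliptic sheaf \cite{Dr2}. So $Y$ covers a geometric component of the Drinfeld modular curve of level $N-\infty$. By Drinfeld's theorem \cite{Dr1}, \cite[\S8]{GR}, this curve has a non-constant map to $E_{x_1}$, and $Z_P$ acts on the pullback of $H^1(E_{x_1})$ by $a_{\dv P}$. In particular $(\mathrm M_1)$ holds.

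\begin{lemma}\label{test}
Let $k$ be $1$ or even, and assume $(\mathrm M_k)$. There are a smooth projective variety $\overline X$ of dimension $k$, a dense open subset $X$, a generically finite map $X\to Y$, and an algebraic correspondence $\gamma:\E_k\to H^k(\overline X)$ with the following property. For a cycle class $Z$ of codimension $k$ on $X\times X$, let $b(Z)$ be the bilinear form on $\E_k$ obtained by pairing the closure of $Z$ with $\gamma\otimes\gamma$. Then, for the pullbacks of the Hecke correspondences,
$$b(Z_1)\ne0,\qquad b(Z_P)=a_{\dv P}\,b(Z_1).$$
\end{lemma}

\begin{pf}
By Lemma \ref{ess}, the image of any such $\gamma$ lies in the image of $H^k_c(X)$. So $b(Z)$ is well defined, and is unchanged by shrinking $X$. For $k=1$ use the modular parametrization.

For even $k$, take an alteration of a suitable component of $Y^0$, pull back the correspondence of $(\mathrm M_k)$, and take its closure. By Lemma \ref{ess}, the forms $b(Z_P)$ can be computed, up to a common non-zero factor, on the constituent of Proposition \ref{mult}. That constituent is a submodule of the image of $H^k_c(Y^0)\to H^k(Y^0)$, on which the cup product is perfect. If it were isotropic, the self-dual module $\E_k$ would occur twice. So $b(Z_1)\neq0$. The second formula follows from Proposition \ref{mult}.
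\end{pf}

\section{Algebraic cycles on products of shtuka spaces}

In this section $B$ is a smooth variety, or the quotient stack of one by a finite group, over an algebraically closed field containing $\F$.

\subsection{\it Gauss classes}

Let $f:T\to B$ be a vector bundle of rank $2n$ with a non-degenerate quadratic form $Q$. An {\em orientation} is a continuous choice of one of the two families of Lagrangian subspaces in the fibres.

\'Etale locally $Q$ is a constant form. Hence the map $Rf_!L_\psi(Q)\to Rf_*L_\psi(Q)$ is an isomorphism of local systems of rank one, placed in degree $2n$ \cite{De1}. Let $I\subset T$ be a Lagrangian subbundle. On every non-zero fibre of $T\to T/I$ the function $Q$ is affine linear and non-constant. So the direct image of $L_\psi(Q)$ on $T/I$ with compact supports is supported on the zero section, and by duality so is the ordinary direct image. It follows that the cycle class $[I]$ generates $R^{2n}f_*L_\psi(Q)$. This class makes sense because $Q$ vanishes on $I$. It is constant in connected families of Lagrangians, so an orientation defines a class
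$$\vartheta\in H^{2n}(B,Rf_!L_\psi(Q)).$$

A {\em Gauss datum} consists of an oriented $(T,Q)$, a vector bundle $U$ with a quadratic form $\kappa$, a linear map $\iota:U\to T$, and a subbundle $\iota':\Fr^*U\to T$, such that
$$Q(\iota u+\iota'u')=\kappa(u)-(\Fr^*\kappa)(u').$$
Let $u\mapsto\ta u$ be the relative Frobenius $U\to\Fr^*U$, and put
$$w:U\to T,\qquad w(u)=\iota(u)-\iota'(\ta u).$$
The map $w$ is finite. Indeed, its composite with a local retraction onto $\Fr^*U$ is a linear map minus Frobenius. Moreover $Q\circ w=\kappa-\kappa^q$, so $\kappa$ trivializes $w^*L_\psi(Q)$. We may therefore integrate $w^*\vartheta$ along the fibres of $U$. The result is the {\em Gauss class}
$$z\in H^{2j}(B),\qquad j=n-\mathrm{rk}\,U.$$
It commutes with base change.

\begin{lemma}\label{gauss}
{\rm(a)} Let $I\subset T$ be a Lagrangian subbundle such that $\Fr^*U\to T/I$ is a subbundle. Regard $s=w\bmod I$ as a section of $T/I$ over $U$. Its zero scheme is finite over $B$, and $\kappa$ takes values in $\F_q$ on it. Let $c_t$ be the image on $B$ of the part of the localized top Chern class of $s$ on which $\kappa=t$. Then, up to a locally constant non-zero factor,
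$$z=\sum_{t\in\F_q}\psi(t)\,c_t.$$

{\rm(b)} The class $z$ is algebraic.
\end{lemma}

\begin{pf}
(a) The map $s$ is finite for the same reason as $w$. On its zero scheme $\kappa-\kappa^q=Q\circ w=0$. Since $s$ is proper, $w^*\vartheta$ depends only on the image of $\vartheta$ in the cohomology with supports proper in the direction of $T/I$. That image is a non-zero multiple of $[I]$. The pullback of $[I]$ is the localized top Chern class of $s$, multiplied by the ratio of our two trivializations of $w^*L_\psi(Q)$. They come from the sections $0$ and $\kappa$ of the Artin--Schreier torsor, so the ratio is $\psi(\kappa)$.\footnote{The opposite convention for $L_\psi$ replaces $\psi$ by its inverse, which makes no difference below.}

(b) Let $G\to B$ be the bundle of Lagrangians in the chosen family. By (a), the pullback of $z$ is algebraic on the open subset where the Lagrangian meets $\Fr^*U$ trivially. The lines in $\Fr^*U$ form a variety of dimension $n-j-1$, and containing a given isotropic line is a condition of codimension $n-1$. So the complement has codimension at least $j$, and by purity $z$ is algebraic on all of $G$. Multiply by a power of a relatively ample class and push forward to $B$.
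\end{pf}

\subsection{\it The Maslov bundle}\label{maslov}

For a sheaf on $\cC\times B$ we write $H^i$ for its direct images on $B$. Suppose we are given the following.
\begin{itemize}
\item Bundles $\cW_0,\dots,\cW_m$ on $\cC\times B$ with $\omega$-valued symplectic forms, isometrically identified away from finitely many legs in $C^\circ(B)$. Each $\cW_{i-1}\cap\cW_i$ has colength two in both neighbours, compatibly with base change.
\item Lagrangian subbundles $\cL\subset\cW_0$ and $\cL'\subset\cW_m$, with no non-zero sections on any fibre.
\item An effective divisor $D$ on $C^\circ$, defined over $\F_q$ and disjoint from the legs. We take it so large that twisting by $D$ kills $H^1$, and twisting by $-D$ kills $H^0$, on all fibres of the finitely many families of bundles under discussion.
\end{itemize}
The bundle $\mathbb V=H^0(\cW_i(D)/\cW_i(-D))$ does not depend on $i$, and it is symplectic under the sum of residues. The sheaves $\cW_i$, $\cL(D)$ and $\cL'(D)$ define Lagrangian subbundles $O$, $L$ and $L'$ of $\mathbb V$. By the residue theorem and Riemann--Roch, the $\Lambda_i=H^0(\cW_i(D))$ are Lagrangian subbundles too. Consider the cyclic sequence
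$$(l_i)=(O,\ L,\ \Lambda_0,\dots,\Lambda_m,\ L').$$
Let $T$ be the middle homology of the complex
$$\bigoplus_i l_i\cap l_{i+1}\longrightarrow\bigoplus_i l_i\longrightarrow\mathbb V,$$
where the first map is $(y_i)\mapsto(y_i-y_{i-1})$ and the second is the sum. Thomas \cite{Th} proved, for any cyclic sequence of Lagrangians over a field of characteristic $\neq2$, that
$$Q(v)=\sum_{i<j}\langle v_i,v_j\rangle$$
is a well defined non-degenerate quadratic form on this homology.

Put $U=H^0(\cW_0/\cL)$ and $U'=H^0(\cW_m/\cL')$. These are vector bundles, since by Serre duality the corresponding $H^1$ vanish. Lift $u\in U$ to $\lambda\in\Lambda_0$. As $u$ has no pole along $D$, we can write $-\lambda=v_O+v_L$ with $v_O\in O$ and $v_L\in L$. Put
$$\iota(u)=(v_O,v_L,\lambda,0,\dots,0)\in T,\qquad\kappa(u)=\langle v_O,v_L\rangle.$$
These do not depend on the choices. Define $\iota':U'\to T$ and $\kappa'$ in the same way from $O$, $L'$ and $\Lambda_m$.

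\begin{lemma}\label{T}
$T$ is a vector bundle of rank $\mathrm{rk}\,U+\mathrm{rk}\,U'+2m$. The maps $\iota$ and $\iota'$ are subbundles, and
$$Q(\iota u+\iota'u')=\kappa(u)-\kappa'(u').$$
\end{lemma}

\begin{pf}
On each fibre $O\cap L\cap\Lambda_0=H^0(\cL)=0$. So the first map of the complex is injective, and dually the second is surjective. Let $\mathrm{rk}\,\mathbb V=4c$. Then $O\cap L$ has rank $c$, and $L\cap\Lambda_0=H^0(\cL(D))$ has rank $c-\mathrm{rk}\,U$. The same holds for $L'$. Also $\Lambda_{i-1}\cap\Lambda_i=H^0((\cW_{i-1}\cap\cW_i)(D))$ has rank $2c-2$. This gives the first assertion.

Suppose $\iota'(u')$ is the boundary of $(y_i)$. Its components in $L,\Lambda_0,\dots,\Lambda_{m-1}$ vanish. So the $y_i$ between $O$ and $\Lambda_m$ are equal, and lie in $O\cap L\cap\Lambda_0=0$. Hence the lift of $u'$ lies in $L'$, and $u'=0$. The argument for $\iota$ is symmetric. The formula follows by substitution, using $v_O+v_L+\lambda=0$ and its analogue for $u'$.
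\end{pf}

We only use chains of the form $\cW_i=W_i\otimes V_i^\vee\otimes V'_i$, with factors of rank two. The symplectic form is the product of the three determinant pairings. The Lagrangians $\cL$ and $\cL'$ come from line subbundles of $W_0$ and $W_m$.

\begin{lemma}\label{orient}
Suppose some line subbundle of $V'_0$ is a subbundle of every $V'_i$. Suppose also that the assumptions above remain true when the $V'_i$ are replaced by the associated graded bundles. Then $T$ is orientable.
\end{lemma}

\begin{pf}
Multiplying the extension classes by $t$ deforms the chain $V'_i$ over $B\times\mathbb A^1$, with constant determinants, to a split chain at $t=0$. This deforms $T$. The double cover of orientations is pulled back from $B$, since $p\ne2$. At $t=0$ the group $\Gm$ acts on the $V'_i$ with weights $\pm1$, preserving the symplectic forms and all the Lagrangians. So $T$ is the sum of two isotropic weight spaces, and either one orients it.
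\end{pf}

\subsection{\it Extensions and Hecke eigenvalues}\label{ext}

Let $M$ be a line bundle of large degree on $C$, and put $A=\omega\otimes M^{-1}$. A linear form $\xi\in H^0(M^2)^*=\mathrm{Ext}^1(M,A)$ defines an extension
$$0\to A\to W_\xi\to M\to0,\qquad\det W_\xi=\omega.$$
Let $H=V^\vee\otimes V'$ with $\det V=\det V'$. For $\cW_0=W_\xi\otimes H$ and $\cL=A\otimes H$ we have $U=H^0(M\otimes H)$, and
\begin{equation}\label{kappa}
\kappa(\varphi)=\langle\xi,\det\varphi\rangle.
\end{equation}
To see this, lift $\varphi$ by a splitting of $W_\xi$ with poles along $D$. This splitting differs from a local regular one by a principal part representing $\xi$. The residue defining $\kappa$ is then the Serre pairing of $\xi$ with $\pm2\det\varphi$. We absorb the constant $\pm2$ in the symplectic form once and for all.

Call $\xi$ {\em good} if $H^1(W_\xi\otimes A^{-1})=0$. The cohomology sequence and Serre duality show that $\xi$ fails to be good exactly when
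\begin{equation}\label{bad}
\xi\hbox{ vanishes on }H^0(C,M^2(-N-\dv\eta))\hbox{ for some }0\ne\eta\in H^0(C,\omega_C).
\end{equation}
If $M$ and $\xi$ are defined over $\F_q$, then $\eta$ can be taken over $\F_q$.

\begin{lemma}\label{PP}
There are line bundles $M$ over $\F_q$ of arbitrarily large degree, with sections $P,P'$ of $M^2$ whose divisors lie in $C^\circ$, such that $a_{\dv P}\ne a_{\dv P'}$ and $\langle\xi,P-P'\rangle=0$ for every $\F_q$-rational $\xi$ that is not good.
\end{lemma}

\begin{pf}
Let $D_1$ be the reduced divisor formed by $v$, $v'$, and the zeros in $C^\circ$ of the finitely many non-zero regular $1$-forms over $\F_q$. For sufficiently divisible $n$ there is a function $f$ with divisor $n(v'-v)$ and $f\equiv1$ modulo $2gN$. Take $M=\cO(\frac n2(D_1+v))$. Let $P$ have divisor $n(D_1+v)$, and put $P'=fP$. By (\ref{bad}), every rational $\xi$ that is not good kills $P-P'$.

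Fix a $p$-adic valuation of $\overline\Q$. At an ordinary point the factor of $a_D$ is a unit. At a supersingular point $u$ the ratio $\alpha_u/\beta_u$ is a root of unity. So for sufficiently divisible multiplicity $m$ the factor is $\alpha_u^m$ or $(m+1)\alpha_u^m$, with $p\mid m$. Hence the valuations of $a_{\dv P}$ and $a_{\dv P'}$ are finite, and differ by that of $\alpha_v^n$.
\end{pf}

\subsection{\it Doubling the number of legs: the proof of Theorem \ref{main3}}

Let $k$ be $1$ or even, and assume $(\mathrm M_k)$. We prove $(\mathrm M_{2k})$.

Take $X$ and $\gamma$ from Lemma \ref{test}. Enlarge $K$ so that they are defined over it, and spread $X\to Y$ out over a smooth variety $\Sigma$ with function field $K$. After shrinking $X$ and $\Sigma$, we may assume that the legs are disjoint, that $X\to\Sigma$ is smooth, and that the sheaf $\mathcal H$ with stalks $H^k_c(X)$ is lisse. We may also assume that, for the shtuka on $X$, some line subbundle of $V_0$ is a subbundle of $V_k$.

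On $X\times X$, which lies over $\Sigma\times\Sigma$, we have two shtukas $V$ and $V'$. Call their legs $x_i$ and $y_i$, and their determinants $\cN$ and $\cN'$. Put $H_i=V_i^\vee\otimes V'_i$, so that $H_k=\ta H_0$. Choose $M$ as in Lemma \ref{PP}, of degree so large that the $A\otimes H_i$ have no sections on any fibre, even after $V'_i$ is replaced by its graded bundle.

Consider shtukas $W$ over $\Sigma\times\Sigma$ with legs $x_1,y_1,\dots,x_k,y_k$, alternating signs $+,-,\dots,+,-$, and determinant datum $\omega\otimes\cN\otimes\cN'^{-1}$. Let $Y^\flat$ be the quasi-compact open substack where $H^1(W_0\otimes A^{-1})=0$. Let $B$ classify a point of
\begin{equation}\label{triple}
Y^\flat\times_{\Sigma\times\Sigma}(X\times X)
\end{equation}
together with a nowhere vanishing map $A\to W_0$. It is open in a vector bundle over (\ref{triple}). On $\cC\times B$ put
$$\cW_{2i}=W_{2i}\otimes V_i^\vee\otimes V'_i,\qquad
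\cW_{2i-1}=W_{2i-1}\otimes V_i^\vee\otimes V'_{i-1}.$$
These bundles are symplectic with values in $\omega$, and $\cW_{2k}=\ta\cW_0$ isometrically. At each step one factor is modified upwards and another downwards at the same point, so consecutive bundles meet in colength two.

Take $\cL=A\otimes H_0$ and $\cL'=\ta\cL$. Choose a large $D$, and shrink $\Sigma$ so that the legs avoid it. Then $(U',\kappa')=\Fr^*(U,\kappa)$. Lemmas \ref{T} and \ref{orient} give a Gauss datum with $j=2k$. Its class $z\in H^{4k}(B)$ is algebraic by Lemma \ref{gauss}. It is therefore the pullback of a cycle $\tilde z$ on (\ref{triple}). We shall detect $\tilde z$ on the diagonal of $\Sigma\times\Sigma$.

Work over the geometric generic point of the diagonal, so that $y_i=x_i$. Put $H^+=\sum H_i$. This bundle contains $H_0$ with colength $k$. The map
\begin{equation}\label{lang}
U=H^0(M\otimes H_0)\longrightarrow H^0(M\otimes H^+),\qquad\varphi\mapsto\varphi-\ta\varphi
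\end{equation}
vanishes exactly on the morphisms of shtukas $V\to V'\otimes M$. On this zero scheme $\det\varphi$ is $\F_q$-rational. For every $P\in H^0(C,M^2)$, let $[Z_P]$ be the image on $X\times X$ of the part of the localized top Chern class of (\ref{lang}) on which $\det\varphi=P$. If $P\neq0$ and $\dv P\subset C^\circ$, this is the pullback of the Hecke correspondence $Z_P$, because the latter is smooth of the expected dimension.

Let $\xi$ be good and $\F_q$-rational. Take $W_{2i}=W_\xi$ for all $i$, with its subbundle $A$, and let $W_{2i-1}$ be an arbitrary upward modification of $W_\xi$ at $x_i$. This defines a map
$$B_\xi=(\mathbb P^1)^k\times X\times X\longrightarrow B.$$

\begin{proposition}\label{compute}
Up to a non-zero factor, the integral of $z|_{B_\xi}$ over $(\mathbb P^1)^k$ equals
$$\sum_{P\in H^0(C,M^2)}\psi(\langle\xi,P\rangle)\,[Z_P].$$
\end{proposition}

\begin{pf}
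Near $x_i$ choose a parameter $t$ and bases $(e_1,e_2)$, $(f_1,f_2)$, $(g_1,g_2)$ of $W_\xi$, $V_{i-1}^\vee$, $V'_{i-1}$ such that
$$W_{2i-1}=\langle t^{-1}e_1,e_2\rangle,\qquad V_i^\vee=\langle f_1,tf_2\rangle,\qquad V'_i=\langle t^{-1}g_1,g_2\rangle.$$
The quotient of $\cW_{2i-2}$ by $\cW_{2i-2}\cap\cW_{2i}$ has basis $e_1f_2g_2$, $e_2f_2g_2$. Intersecting further with $\cW_{2i-1}$ adds the single vector $e_2f_2g_1$. Hence
$$R_i=(\Lambda_{2i-2}\cap\Lambda_{2i})/(\Lambda_{2i-2}\cap\Lambda_{2i-1}\cap\Lambda_{2i})$$
is a line bundle, of degree one on the $i$-th factor $\mathbb P^1$ and of degree zero on the others. Put $R=\bigoplus R_i$.

Let $T_0$ be the Maslov bundle of the chain $\cW_0,\cW_2,\dots,\cW_{2k}$. Let $T^+\subset T$ consist of the classes of vectors whose components in the odd $\Lambda_i$ vanish. Comparing the boundaries in the two complexes gives an exact sequence
$$0\to R\to T^+\to T_0\to0,$$
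and $Q|_{T^+}$ is pulled back from $T_0$. With $u=\mathrm{rk}\,U$, the ranks of $T$, $T^+$ and $T_0$ are $2u+4k$, $2u+3k$ and $2u+2k$. So $T^+=R^\perp$ and $T/T^+=R^\vee$.

On $B_\xi$ we have $L=L'$. For $v\in T^+$, let $\bar v_i\in H^0(M\otimes H_i(D))$ be the image of its component in $\Lambda_{2i}$, and put $\mu(v)=\sum\bar v_i$. Modulo $L$ this sum equals $-v_O$, so it has no pole along $D$. We obtain a well defined map
$$\mu:T^+\to H^0(M\otimes H^+).$$
It is surjective. Indeed, a section of $M\otimes H^+$ is a sum of sections of the $M\otimes H_i(D)$. These lift to the $\Lambda_{2i}$, and the sum of the lifts lies in $O+L$. So $I=\ker\mu$ has rank $u+2k$.

We claim that $I$ is isotropic. Let $\mu(v)=0$. Since the legs are distinct,
$$(H_0+\dots+H_{i-1})\cap(H_i+\dots+H_k)=H_{i-1}\cap H_i.$$
So the partial sum $\bar v_0+\dots+\bar v_{i-1}$ is a section of $M\otimes(H_{i-1}\cap H_i)(D)$, and it lifts to $\Lambda_{2i-2}\cap\Lambda_{2i}$. After changing the image of $v$ in $T_0$ by the corresponding boundary, all $\bar v_i$ vanish. Then all components of $v$ lie in $L$, and $Q(v)=0$.

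Thus $I$ is Lagrangian. The map $w$ lands in $T^+$, and $\mu\circ w$ is the map (\ref{lang}). Its Frobenius part is the subbundle $H^0(M\otimes H_k)\subset H^0(M\otimes H^+)$, so Lemma \ref{gauss}(a) applies. By (\ref{kappa}) and the excess intersection formula, $z|_{B_\xi}$ is a non-zero multiple of
$$c_k(R^\vee)\cdot\sum_P\psi(\langle\xi,P\rangle)\,[Z_P].$$
The integral of $c_k(R^\vee)$ over $(\mathbb P^1)^k$ is $\pm1$.
\end{pf}

Now we can finish the proof of Theorem \ref{main3}. The bilinear form
$$\sum_P\psi(\langle\xi,P\rangle)\,b([Z_P])$$
is non-zero for some good rational $\xi$. Otherwise Fourier inversion on the finite group $H^0(C,M^2)$ would give $b(Z_P)=b(Z_{P'})$ for the two sections of Lemma \ref{PP}, contradicting Lemma \ref{test}.

Let $\mathcal H'\subset\mathcal H$ be the lisse subsheaf given by the preimage of $\gamma(\E_k)$ under $H^k_c(X)\to H^k(\overline X)$. It maps onto $\gamma(\E_k)$. Pairing with $\tilde z$ defines a map of sheaves on $\Sigma\times\Sigma$, from the sheaf with stalks $H^{2k}_c(Y^\flat)$ to $(\mathcal H'\boxtimes\mathcal H')^\vee$. By Proposition \ref{compute}, at the generic point of the diagonal this map does not kill the class of the proper variety $(\mathbb P^1)^k$ attached to $\xi$. The target is lisse, so the map is non-zero at the generic point of $\Sigma\times\Sigma$.

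Over that point, take the closure of $\tilde z$ in $Y^\flat\times\overline X\times\overline X$ and compose it with $\gamma\otimes\gamma$. We get a non-zero algebraic map $\E_{2k}\to H^{2k}(Y^\flat)$. This is $(\mathrm M_{2k})$. Since $(\mathrm M_1)$ holds, Theorem \ref{main3} follows by induction.

\section{Finite dimensionality of motives of surfaces}

\subsection{\it Fourier transform and quadratic twists}\label{four}

From now on $k$ is a sufficiently large power of $2$. Let $J$ be the Jacobian of $C$ over $\F$, with a Poincar\'e bundle $\mathcal K$ defined over $\F_q$. On $C\times J$ put
$$M=\ta\mathcal K\otimes\mathcal K^{-1}(\tfrac k2\infty).$$
Let $\cV\to J$ be the vector bundle $H^0(M^2)$. The map $J\to\Pic^k(C)$ given by $M^2$ is \'etale and surjective. So the blow-up of the zero section of $\cV$ is smooth over $\Sym^kC$.

Take the direct image of $\cE^{\boxtimes k}$ on $\Sym^kC$, and its two summands on which the symmetric group acts trivially or by the sign. Pull them back to the blow-up and push them down to $\cV$. We get pure motives $\cF^+$ and $\cF^-$. Off the zero section their realizations are, up to shift, simple perverse sheaves. Let $\mathcal P^\pm$ be the intermediate extensions of these sheaves to $\cV$.

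\begin{lemma}\label{invert}
An endomorphism of $\cF^\pm$ whose realization is non-zero at the generic point is invertible off the zero section.
\end{lemma}

\begin{pf}
By simplicity the realization is a non-zero scalar there. Each geometric stalk is a summand of a sum of copies of some $\cE_{x_1}\otimes\dots\otimes\cE_{x_k}$. So it is a shift of a finite dimensional Chow motive. By Kimura's nilpotence theorem the endomorphism is invertible on every stalk.
\end{pf}

Let $\FT:\DM(\cV)\to\DM(\cV^*)$ be the Fourier transform, without shift:
$$\FT(\cA)=\mathrm{pr}_{2!}\bigl(\mathrm{pr}_1^*\cA\otimes L_\psi(\langle\xi,P\rangle)\bigr).$$
The proof of the inversion formula in \cite[1.2.2]{Lau} uses only base change, the projection formula, additivity of $L_\psi$, and $h_c(\mathbb A^1,L_\psi)=0$. All of these hold for motives. So $\FT$ is an equivalence, and its inverse is the transform for $\psi^{-1}$ twisted by $(n)[2n]$, where $n=\mathrm{rk}\,\cV$. Both functors preserve weights $\le0$. Hence $\FT$ preserves pure motives and hulls.

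Let $\Omega\supset\F$ be an algebraically closed field. Let $\tilde C\to C_\Omega$ be a double cover, branched at $r>0$ distinct points $y_1,\dots,y_r$ of $C^\circ$. Let ${\sf M}(\tilde C)$ be the anti-invariant part of $h(\tilde C,\cE)$. Its realization lies in degree $2$ and has dimension
\begin{equation}\label{rank}
4g-4+\#N+2r.
\end{equation}
Let $\chi$ be the quadratic Kummer motive on $\Gm$. For a geometric point $j$ of $J_\Omega$, trivialize $M_j^2$ at the $y_i$ and put
$$\xi:\Gm^r\to\cV_j^*,\qquad\langle\xi(t),P\rangle=\sum t_iP(y_i),$$
$$\Gamma_j(\cA)=h_c\bigl(\Gm^r,\ \xi^*\FT(\cA)\otimes\chi(t_1\cdots t_r)\bigr).$$
Since $h_c(\Gm,\chi)=0$, the functor $\Gamma_j$ kills motives supported on the zero section.

\begin{lemma}\label{mellin}
{\rm(a)} If $\Gamma_j(\cF^-)=0$ for all $j$, then $\wedge^k{\sf M}(\tilde C)=0$. If $\Gamma_j(\cF^+)=0$ for all $j$, then $\Sym^k{\sf M}(\tilde C)=0$. The same implications hold for the realizations.

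{\rm(b)} If $2g\le r\le k/2$, every $\xi(t)$ is good.

{\rm(c)} The sheaves $\FT(\mathcal P^\pm)$ have non-zero restriction to the good locus in $\cV^*$.
\end{lemma}

\begin{pf}
(a) Integrate first over the $t_i$. Up to a power of the quadratic Gauss sum motive, which is invertible, $\Gamma_j(\cF^\pm)$ equals
$$h_c\bigl(\{P\in\cV_j:\textstyle\prod P(y_i)\ne0\},\ \cF^\pm\otimes\chi(\prod P(y_i))\bigr).$$
The cover $\tilde C$ defines a quadratic Artin motive on $\Sym^k(C-\{y_i\})$. On each complete linear system it is ramified exactly along the hyperplanes $P(y_i)=0$, so there it equals $\chi(\prod P(y_i))$. Twist the relevant summand on $\Sym^k(C-\{y_i\})$ by this motive, and take its direct image with compact supports on $\Pic^k(C)$. The displayed motive is $h_c(\Gm)$ tensored with the stalk of this direct image at $M_j^2$. So the hypothesis says that the direct image vanishes. By the K\"unneth formula its further direct image to a point is $\wedge^k{\sf M}(\tilde C)$ or $\Sym^k{\sf M}(\tilde C)$.

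(b) Let $\eta$ be a non-zero regular $1$-form. Since $r>2g-2$, some $y_i$ is not a zero of $\eta$. By Riemann--Roch, $M^2(-N-\dv\eta)$ has a section which is non-zero at $y_i$ and vanishes at the other branch points. So (\ref{bad}) does not hold.

(c) Take $r=k/2$. By (\ref{rank}) both $k$-th powers of the realization of ${\sf M}(\tilde C)$ are non-zero. The perverse constituents of $\cF^\pm$ other than $\mathcal P^\pm$ are supported on the zero section. Now apply (a) and (b).
\end{pf}

\subsection{\it Poisson summation}

Let $\mathcal B$ be a dense open subset of the moduli space of rank two bundles on $\cC$ with determinant $\omega$. We choose it over $\F_q$, independently of $k$, so that it consists of simple bundles and carries a universal bundle $V$ with a line subbundle. Put $H=V^\vee\otimes\ta V$. For large $k$ the sections of $M\otimes H$ form a vector bundle $\mathbf H$ over $\mathcal B\times J$, and we have the map
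$$d:\mathbf H\to\cV,\qquad\varphi\mapsto\det\varphi.$$
Let $K$ be the extension of $\F(\cV)$ obtained by ordering the zeros of the generic section $P$. Its Galois group is the symmetric group. A map $\varphi:V\to\ta V\otimes M$ with determinant $P$ makes $V\otimes\mathcal K$ a shtuka with determinant datum $(\omega\otimes\mathcal K^2,P)$. Let $Y$ be the corresponding stack.

\begin{lemma}\label{dense}
The geometric generic fibre of $d$ is a dense open subset of the coarse space of $Y$.
\end{lemma}

\begin{pf}
The automorphisms of a simple $V$ with determinant one are $\pm1$, and they fix $\varphi$. So only density needs proof. The stack of all triples $(V,\mathcal K,\varphi)$ is locally the kernel of a map of vector bundles over the smooth irreducible stack of pairs $(V,\mathcal K)$. If the image of one of its components has codimension $c$, it follows that $c\le h^1(M\otimes H)$ at its generic point.

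Let $e$ be the maximum of $2\deg V_1-\deg V$ over the line subbundles $V_1\subset V$. It is bounded below independently of $V$. The bundle $M\otimes H$ is filtered by line bundles of degrees $\frac k2-e$, $\frac k2$, $\frac k2$, $\frac k2+e$.

If $e>k/2$, then $\varphi$ preserves the maximal line subbundle. This does not happen at a generic point of $Y$. Indeed, reducible shtukas form countably many families of dimension $k/2$: half of the legs modify the invariant line, and only these contribute parameters. So $e\le k/2$, and $h^1(M\otimes H)$ is bounded independently of $k$. If it is non-zero, then $e\ge k/2-\deg\omega$. The codimension of this condition tends to infinity with $k$. Hence $c=0$ for large $k$.
\end{pf}

Let $\mathcal R$ be the scheme over $J$ of pairs of good classes $\xi,\xi'$ with an isomorphism $W_\xi\cong W_{\xi'}$ of determinant one. Let $p_1,p_2:\mathcal R\to\cV^*$ be the projections. To give $\xi'$ and the isomorphism is to give a nowhere vanishing map $A\to W_\xi$. So $p_1$ makes $\mathcal R$ an open subset, with non-empty fibres, of a vector bundle over the good locus. By symmetry so does $p_2$. The functors
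$$\Phi_i=p_i^*\circ\FT$$
therefore preserve pure motives and hulls. Put $\cA=d_!\uno$.

\begin{lemma}\label{poisson}
There is an isomorphism $\Phi_1\cA\cong\Phi_2\cA$ in $\DM(\mathcal R)$.
\end{lemma}

\begin{pf}
For a bundle $U$ with a quadratic form $\kappa$, let $G(U,\kappa)$ be the direct image with compact supports of $L_\psi(\kappa)$ on the base. Apply Section \ref{maslov} over $\mathcal R\times\mathcal B$, with $m=0$, $\cW_0=W_\xi\otimes H$, and the two embeddings of $A\otimes H$. By (\ref{kappa}), the motives $\Phi_1\cA$ and $\Phi_2\cA$ are the direct images with compact supports of $G(U,\kappa)$ and $G(U',\kappa')$ on $\mathcal R$.

By Lemma \ref{T}, $U$ and $U'$ are orthogonal complements of each other in $T$, of the same rank $u$. The motive $G(T,Q)(u)[2u]$ is \'etale locally the unit, so it is an Artin motive of rank one. Its realization is trivial by Lemma \ref{orient}, so it is the unit.

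Now compute the direct image of $L_\psi(Q(t+u')-Q(u'))$ from $T\oplus U'$ in two ways. The function is affine linear in $u'$. Integrating over $u'$ forces $t\in U$, and gives $G(U,\kappa)(-u)[-2u]$. Translating $t$ by $u'$ gives $G(T,Q)\otimes G(U',\kappa')$. Hence $G(U,\kappa)\cong G(U',\kappa')$.
\end{pf}

\subsection{\it Vanishing of a wedge power}

\begin{proposition}\label{twist}
If $\tilde C\to C_\Omega$ is branched at $2g$ distinct points of $C^\circ$, then $\wedge^k{\sf M}(\tilde C)=0$.
\end{proposition}

\begin{pf}
{\em Step 1: a pure model.} Compactify $\mathbf H$ over $\cV$ and take a smooth Galois alteration \cite[Th.~7.3]{dJ}. Let $\cY\in\DM(\cV)$ be the invariant part of its relative motive. For a small dense open $\mathbf H'\subset\mathbf H$, put $\cA'=d_!\uno_{\mathbf H'}$. We have a distinguished triangle
$$\cA'\longrightarrow\cY\longrightarrow\partial\longrightarrow\cA'[1],$$
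where $\partial$ is a summand of the motive of the boundary. So $\cA'\to\cY$ is a hull.

By Lemma \ref{ess}, $\E_k$ does not occur in the generic stalk of $\partial$. By Lemma \ref{dense} and Proposition \ref{mult}, it occurs exactly once in $H^k$ of the generic stalk of $\cY$, and the constituent is $\E_k$ as a $\Gal(\overline K/K)$-module. The symmetric group has two characters. So, as a Galois module over $\F(\cV)$, the constituent is the generic stalk of $\cF^+$ or of $\cF^-$. Call this motive $\cF$, and write $\mathcal P$ for the corresponding perverse sheaf.

{\em Step 2: the correspondence.} Theorem \ref{main3} and Lemma \ref{ess} give morphisms
$$\cF\to d_*\uno_{\mathbf H'},\qquad\cA'\to\cF$$
over the geometric generic point of $\cV$, with non-zero realizations. The second is the transpose of the first. By multiplicity one and Schur's lemma the realizations are Galois equivariant. Averaging therefore descends both morphisms to $\F(\cV)$ without changing their realizations. They spread out over an open subset of $\cV$. After shrinking $\mathbf H'$ to lie over this subset, they are defined on all of $\cV$ by adjunction.

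The second extends to $\beta:\cY\to\cF$ by Lemma \ref{weights}(a). Dually, the first lifts to $\alpha:\cF\to\cY$, because the fibre of $\cY\to d_*\uno_{\mathbf H'}$ has weights $\ge0$. By multiplicity one, the realization of $\beta\alpha$ is non-zero at the generic point.

{\em Step 3: descent.} Choose a hull $\cA\to\cA^\natural$. The cone of $\cA'\to\cA$ has weights $\le0$. So by Lemma \ref{poisson} the motive $\Phi_1\cA'$ has two hulls,
$$\Phi_1\cA'\to\Phi_1\cY\qquad\hbox{and}\qquad\Phi_1\cA'\to\Phi_1\cA\cong\Phi_2\cA\to\Phi_2\cA^\natural.$$
Each factors through the other. We obtain an endomorphism $f$ of $\Phi_1\cY$ which factors through $\Phi_2\cA^\natural$, and such that $1-f$ factors through $\Phi_1\partial$. By Lemma \ref{weights}(b) there is an endomorphism $\theta$ of $\cF$ with
$$\Phi_1(\theta)=\Phi_1(\beta)\circ f\circ\Phi_1(\alpha).$$
Then $\Phi_1(\beta\alpha-\theta)$ factors through $\Phi_1\partial$.

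On $\ell$-adic complexes $\Phi_1$ is, up to shift, exact for the perverse $t$-structure. Since $p_1$ is smooth with connected fibres over the good locus, $\Phi_1$ sends a simple object to a simple object or to zero, and it distinguishes the simple objects that it does not kill. By Lemma \ref{mellin}(c) it does not kill $\mathcal P$. Since $\mathcal P$ is not a constituent of $\partial$, the sheaf $\Phi_1\mathcal P$ is not a constituent of $\Phi_1\partial$. Hence $\beta\alpha-\theta$ acts by zero on $\mathcal P$. By Step 2 and Lemma \ref{invert}, $\theta$ is invertible off the zero section. So $\Gamma_j(\theta)$ is invertible for every $j$.

{\em Step 4: the torus.} Let $D_0=\sum y_i$. The form $\xi(t)$ kills $H^0(M^2(-D_0))$, but it does not kill $H^0(M^2(-D_0+y_i))$ for any $i$. So $M(-D_0)$ lifts to a subbundle of $W_{\xi(t)}$, with quotient $A(D_0)$. As $\deg D_0=2g$ and $k$ is large, $\mathrm{Ext}^1(A(D_0),M(-D_0))=0$. So over the affine scheme $\Gm^r$ the family $W_{\xi(t)}$ is isomorphic to the constant family $M(-D_0)\oplus A(D_0)$, compatibly with determinants.

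By Lemma \ref{mellin}(b), this means that $\xi$ lifts through $p_1$ to a map $\Gm^r\to\mathcal R$ whose composite with $p_2$ is constant. Now $\Phi_1(\theta)$ factors through a pullback under $p_2$. Hence $\Gamma_j(\theta)$ factors through the tensor product of a constant motive with $h_c(\Gm^r,\chi(t_1\cdots t_r))=0$.

Thus $\Gamma_j(\theta)$ is both invertible and zero, so $\Gamma_j(\cF)=0$ for all $j$. By Lemma \ref{mellin}(a), the $k$-th symmetric or wedge power of ${\sf M}(\tilde C)$ vanishes. The symmetric power has non-zero realization, so the wedge power vanishes.
\end{pf}

\subsection{\it The proof of Theorem \ref{main1}}\label{end}

We first treat the surface of Section \ref{ell}, over $\F$. Let $\varepsilon=\frac12(1-[-1]^*)$, and let ${\sf M}$ be the image of $\varepsilon$ in $h(S)$. By (\ref{dec}) the complement of ${\sf M}$ is a sum of twists of $h(C)$ and Lefschetz motives.

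\begin{proposition}\label{untwist}
The motive ${\sf M}$ is evenly finite dimensional.
\end{proposition}

\begin{pf}
Let $x\in C^\circ(\F_q)$. Choose $2g$ distinct points $y_i\in C(\F[[t]])$ specializing to $x$. The bundle $\cO(\sum y_i)$ has a square root deforming $\cO(gx)$. It defines a double cover $\tilde C$ over $\F[[t]]$, whose special fibre splits over $C-x$. Put $\tilde S=S\times_C\tilde C$. Its generic fibre is smooth and projective. The smooth locus of its special fibre consists of two copies of $S-E_x$.

Let $\varepsilon'$ be the anti-invariant projector of the covering involution. By (\ref{dec}), the image of $\varepsilon\varepsilon'$ in the motive of the geometric generic fibre is the sum of ${\sf M}(\tilde C)$ and Lefschetz motives. By Proposition \ref{twist}, for some $n$,
$$\mathrm{Alt}_n\circ(\varepsilon\varepsilon')^{\otimes n}=0,$$
where $\mathrm{Alt}_n$ is the antisymmetrizer. The left side is a combination of graphs of automorphisms. Specialize this relation on the smooth locus \cite[20.3]{Fu}, and restrict it to the component where all $2n$ coordinates lie in the first copy of $S-E_x$. The graphs involving the covering involution disappear. So the cycle $\mathrm{Alt}_n\circ\varepsilon^{\otimes n}$ vanishes on $(S-E_x)^{2n}$. It is therefore a sum of correspondences, each of which factors in one of its variables through $i^*$ or $i_*$, where $i:E_x\to S$.

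Let $F$ be the Frobenius endomorphism of ${\sf M}$, and put
$$Q_x(t)=(t^2-a_xt+q)(t^2-qa_xt+q^3).$$
The maps $i^*$ and $i_*$ commute with inversion, and the anti-invariant part of $h(E_x)$ is $h^1(E_x)$. Also $i^*F=Fi^*$ and $Fi_*=q\,i_*F$. Hence $i^*\varepsilon\,Q_x(F)=0$ and $Q_x(F)\,\varepsilon\,i_*=0$. Composing our cycle with $(Q_x(F)\varepsilon)^{\otimes n}$ on both sides gives
$$\wedge^n\bigl(Q_x(F)^2\bigr)=0.$$

Apply this to $x=v$ and $x=v'$, with the same $n$. Since $a_v\ne a_{v'}$, the polynomials $Q_v$ and $Q_{v'}$ are coprime. So the identity of ${\sf M}$ is a sum $f+f'$ with $\wedge^nf=\wedge^nf'=0$. Every term in the expansion of $(f+f')^{\otimes(2n-1)}$ contains $n$ factors $f$ or $n$ factors $f'$. Its composite with $\mathrm{Alt}_{2n-1}$ is therefore zero. Hence $\wedge^{2n-1}{\sf M}=0$.
\end{pf}

Now let $S$ be any surface as in Theorem \ref{main1}. By Murre's decomposition \cite{Mu}, finite dimensionality of $h(S)$ follows from the vanishing of a wedge power of $h^2(S)$, and conversely implies it. This vanishing can be checked over $\F$.

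Suppose $S$ is dominated by a family of curves of geometric genus at most one. After a finite base change, $S$ is dominated by a ruled surface, by a product of two curves, or by a surface as in Section \ref{ell}. So $h(S)$ is finite dimensional, by Kimura's theorem and Proposition \ref{untwist}. By the classification of surfaces, this covers every surface not of general type except abelian and K3 surfaces. Abelian surfaces are covered by \cite{Ki}.

A K3 surface is also dominated by such a family. In characteristic zero this is the theorem of Bogomolov and Mumford, which implies that every point lies on a curve of geometric genus at most one \cite[Ch.~13]{Hu}. In characteristic $p$, extend scalars to the algebraic closure of $\F(S)$. Lift the surface to characteristic zero \cite{De2}, together with its tautological point. Specializing a curve through the lifted point gives a curve of geometric genus at most one through the generic point of $S$. This curve spreads out to a dominating family. Theorem \ref{main1} is proved.

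\subsection{\it A remark on $K$-groups: the proof of Theorem \ref{main2}}

Let $S$ be geometrically connected over $\F_q$, with $h(S)=\bigoplus h^i(S)$. By Theorem \ref{main1}, nilpotence and the Weil conjectures, Frobenius on $h^i(S)$ is killed by a polynomial whose roots have absolute value $q^{i/2}$. It acts on the motivic cohomology $H^a(S,\Q(j))$ by $q^j$ \cite{So}. So only $h^{2j}(S)$ contributes to this group.

For $j\le1$ the group vanishes unless $a=2j$, as it does for every smooth projective variety over a finite field. For $j=2$ the same holds because $h^4(S)$ is the square of the Lefschetz motive. For $j>2$ the group is zero. Hence $K_n(S)\otimes\Q=0$ for $n>0$.

If $S$ is the minimal regular model of an elliptic curve $E$, the localization sequence now gives
$$K_2(E)\otimes\Q\cong\bigoplus_uK'_1(S_u)\otimes\Q.$$
The summand at a place $u$ is one dimensional if the reduction is split multiplicative, and zero otherwise; see \cite{KY}. This proves Theorem \ref{main2}.

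\begin{remark}
{\rm The finite ground field is used for the modular parametrization, for the Gauss class, and in Proposition \ref{untwist}. The cycles depend on $q$, and the argument gives no result in characteristic zero. The hypothesis $p\ne2$ is used for the quadratic forms and the double covers.}
\end{remark}

\end{document}
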